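\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28truemm]{geometry}
\usepackage{hyperref}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\I{\mathcal I}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\step}[1]{\smallskip\noindent{\em #1.}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[MMP for lc pairs along K\"ahler morphisms]{On termination of minimal model program for log canonical pairs along K\"ahler morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a log canonical pair which is proper and K\"ahler over an arbitrary complex analytic space has a finite minimal model program with scaling around a compact subset of the base. We assume neither projectivity, nor $\Q$-factoriality, nor the existence of a minimal model. We also construct a log minimal model or a Fano fibration over the whole base.
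\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the minimal model program (MMP) for log canonical (lc) pairs along proper morphisms of complex analytic spaces that need not be projective.

For projective morphisms to Stein spaces, Enokizono and Hashizume \cite[Theorem 1.1]{EH} constructed a finite MMP with scaling of an ample divisor, provided that the pair has a log minimal model or its log canonical divisor is not pseudo-effective. Good minimal models of projective pairs have since been obtained in \cite{O1,O2}, so the proviso can be dropped by \cite[Theorem 1.7]{EH}. For algebraic lc pairs, Hu and Huang \cite{HuH} proved that every MMP with ample scaling terminates (see also \cite{Has}).

Without projectivity, the known results mostly concern compact spaces. Hacon and Xie \cite{HX} treated generalized klt pairs with big boundary. Hacon and Wang \cite{HW} and Hu and Liu \cite{HL} proved termination with K\"ahler scaling for klt and dlt pairs, respectively, on strongly $\Q$-factorial compact K\"ahler spaces. Over a non-compact base, the results we know of are for one-parameter families \cite{DHP,HLR,HL2,Mat}.

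Our purpose is to remove projectivity from \cite[Theorem 1.1]{EH}, together with the Stein hypothesis and the proviso. The terminology is explained in Definitions \ref{def-classes} and \ref{def-step}.

\begin{thm}[cf.~{\cite[Theorem 1.1]{EH}, \cite[Theorem 1.3]{HL}}]\label{main}
Let $\pi\colon X\to Y$ be a proper morphism from a normal analytic variety to a complex analytic space, and let $W\subset Y$ be a compact semianalytic subset with connected preimage. Let $(X,\Delta)$ be an lc pair, and let $\omega\in H^{1,1}_{\rm BC}(X)$ be K\"ahler on the fibers over $W$. After shrinking $Y$ around $W$, there is a finite sequence of extremal steps of a $(K_X+\Delta)$-MMP with scaling of $\omega$
$$(X,\Delta)=(X_0,\Delta_0)\dashrightarrow(X_1,\Delta_1)\dashrightarrow\cdots\dashrightarrow(X_m,\Delta_m)$$
over $Y$, in which every $X_i$ is K\"ahler over $W$, such that the following hold.
\begin{enumerate}[(1)]
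\item If $K_X+\Delta$ is pseudo-effective on the very general fiber of $\pi$, then $(X_m,\Delta_m)$ is a log minimal model. Otherwise it is a Mori fiber space.
\item In the first case, $(X_m,\Delta_m)$ is a good minimal model if $(X,\Delta)$ has one. This always holds when $(X,\Delta)$ is klt and $\Delta$ is a $\Q$-divisor.
\end{enumerate}
\end{thm}

The conditions on $W$ are harmless. Every compact set has arbitrarily small compact semianalytic neighborhoods, and the components of the preimage can be treated separately. For general lc pairs, the theorem goes beyond \cite{HL} even when $Y$ is a point. There is also a version in which the base is not shrunk.

\begin{thm}[cf.~{\cite[Theorem 1.8]{EH}}]\label{global}
Let $(X,\Delta)$ be an lc pair, and let $\pi\colon X\to Y$ be a proper morphism such that some class in $H^{1,1}_{\rm BC}(X)$ is K\"ahler on all fibers. Then there is a $(K_X+\Delta)$-negative bimeromorphic contraction $(X,\Delta)\dashrightarrow(X',\Delta')$ over $Y$, with $X'$ locally K\"ahler over $Y$, such that either
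\begin{itemize}
\item $K_{X'}+\Delta'$ is nef on all fibers, or
\item $-(K_{X'}+\Delta')$ is ample for a contraction $X'\to Z$ over $Y$ with $\dim Z<\dim X'$.
\end{itemize}
\end{thm}

We do not prove that an arbitrary choice of extremal rays terminates, nor that the log minimal model is good for every lc pair. The proofs use the recent preprints \cite{HX,HL,O1,O2}, and \cite{HL} in turn rests on a preprint of OpenAI. The statements we need are listed in Section \ref{sec2}.

The paper is arranged as follows. Sections \ref{sec3} and \ref{sec4} supply the contractions. We contract the thickenings of a fiber by the multiplier ideal method of \cite{HX}, and we show that the resulting formal contraction converges, in the spirit of \cite{Ar,Fk,Bin}. Section \ref{sec5} contains the termination argument. It adapts the induction of \cite[Section 5]{BCHM} and \cite{B1}. Over a base of positive dimension, the divisor of a function on $Y$ takes the place of a non-vanishing theorem. In Section \ref{sec6} we prove Theorems \ref{main} and \ref{global}, using the very general scaling classes of \cite{HH,EH}.

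\section{Preliminaries}\label{sec2}

Except in Section \ref{sec3}, we fix a space $Y$ and a compact semianalytic subset $W$. All spaces $X$ are proper over a neighborhood of $W$ and are regarded as germs along the preimage $X_W$. Thus $H^2(X_W,\R)$ has finite dimension, and an analytic subset has finitely many irreducible components. A {\em curve} is a compact curve in a fiber over $W$. A {\em contraction} is a proper morphism $f$ with $f_*\O=\O$. We write $B=B^+-B^-$ for the decomposition of an $\R$-divisor into effective divisors without common components.

\begin{defn}[Classes]\label{def-classes}
A {\em class} is an element of the real Bott--Chern group $H^{1,1}(X)=H^1(X,\O_X/\R)$. We use the same symbol for a class and its pullbacks, and for an $\R$-line bundle and its class.

A class is {\em K\"ahler} if it is K\"ahler on each fiber over $W$. It is {\em nef} if its sum with any K\"ahler class is K\"ahler, and {\em semi-ample} if it is the pullback of a K\"ahler class by a morphism over $Y$. It is {\em pseudo-effective} if its sum with any K\"ahler class is pseudo-effective on the very general fiber over some neighborhood of $W$. A {\em modification} is a bimeromorphic morphism from a smooth variety which has a K\"ahler class.
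\end{defn}

We use the following standard facts. A class that is K\"ahler on a fiber contains a K\"ahler form near that fiber (cf.~\cite[Proposition 3.3]{DP}). On a modification of a smooth variety, every class is a pullback plus an exceptional divisor. If $\omega$ is K\"ahler, the norm of the homology class of a curve $C$ is bounded by a constant multiple of $\omega\cdot C$. Hence curves of bounded degree lie in finitely many homology classes, and all elements of $H^2(X_W,\R)$ close to $\omega$ are positive on curves. In particular, a semi-ample class is a positive combination of elements of $H^2(X_W,\Z)$ that are non-negative on curves.

\begin{defn}[Transforms and positive parts]
Let $X\dashrightarrow X'$ be a bimeromorphic contraction. A class $\xi'$ on $X'$ is the {\em transform} of a class $\xi$ on $X$ if $\xi=\xi'+E_\xi$ on a common modification, with $E_\xi$ exceptional over $X'$.

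Suppose that $\gamma=P+N$ on a modification, where $P$ is the pullback of a nef class from a normal bimeromorphic model, and $N\geq0$ is exceptional over that model. We call $P$ and $N$ the {\em positive} and {\em negative parts} of $\gamma$.
\end{defn}

Let $P'$ be nef and $N'\ge 0$. The negativity lemma gives the following.
\begin{itemize}
\item[(N1)] If $\gamma=P'+N'$, then $N\leq N'$. In particular, positive parts are unique.
\item[(N2)] If $\gamma$ comes from $X$, $F\geq0$ is exceptional over $X$, and $\gamma+F=P'+N'$, then $F\leq N'$.
\end{itemize}

\begin{defn}[Steps]\label{def-step}
Let $\gamma$ be a class on $X$. A {\em $\gamma$-step} is a diagram $X\xrightarrow{f}Z\xleftarrow{f^+}X^+$ of bimeromorphic morphisms of normal varieties with K\"ahler classes, such that $f$ is not an isomorphism, $f^+$ is small, and both $-\gamma$ and the transform $\gamma^+$ are K\"ahler over $Z$. The {\em modified locus} is the preimage of the set over which $f$ or $f^+$ is not an isomorphism. By negativity, $E_\gamma$ is effective and its support is the modified locus. A {\em Fano contraction} is a contraction $f\colon X\to Z$ with $\dim Z<\dim X$ and $-\gamma$ K\"ahler over $Z$.

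We call $f$ {\em extremal} if $H^{1,1}(X)=\R\gamma\oplus f^*H^{1,1}(Z)$. It is {\em with scaling of $\omega$} if $\gamma+\lambda\omega$ is nef and $f$-trivial for some $\lambda>0$.

A sequence of $(K_X+\Delta)$-steps ends with a {\em log minimal model} if the last transform of $K_X+\Delta$ is nef. The model is {\em good} if this transform is a semi-ample $\R$-line bundle locally over $Y$. The sequence ends with a {\em Mori fiber space} if its last term has an extremal Fano contraction.
\end{defn}

\begin{lem}\label{descent}
Let $f\colon X\to Z$ be a contraction of normal varieties with $R^1f_*\O_X=R^2f_*\O_X=0$, where $X$ has a K\"ahler class. Locally over $Z$, the morphism $f$ is projective, every element of $H^2(X,\Z)$ comes from a line bundle, and every class comes from an $\R$-line bundle. A class that is trivial on the contracted curves is a pullback from $Z$.
\end{lem}

\begin{proof}
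We have $R^1f_*\O_X^*\cong R^2f_*\Z$ and $R^1f_*(\O_X/\R)\cong R^2f_*\R$. This gives the local assertions, where for projectivity we approximate a K\"ahler class by a rational one. A numerically trivial $\R$-line bundle on a projective fiber is zero in real cohomology. Since $R^1f_*\Z\subset R^1f_*\O_X=0$, we also have $f_*(\O_X/\R)=\O_Z/\R$. The Leray spectral sequence gives the last assertion.
\end{proof}

For projective morphisms we freely use the analytic versions of Kawamata--Viehweg vanishing and of \cite{BCHM}, for which we refer to \cite{F1}. We also need the following results.

\begin{thm}[{\cite[Theorems 1.7 and 1.8]{EH}, with \cite{O1,O2,HL}}]\label{proj}
Let $(X,\Delta)$ be an lc pair, projective over $V$, with $K_X+\Delta$ pseudo-effective over $V$. Near any compact subset of $V$, there is a bimeromorphic contraction of $(X,\Delta)$ to a good minimal model over $V$ which is projective over $V$.
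\end{thm}

\begin{thm}[{\cite[Theorem 1.5]{HX}}]\label{HX}
Let $M$ be a compact K\"ahler manifold, $B$ an snc boundary with $\fl B=0$, and $\beta$ a K\"ahler class. There is a finite sequence of extremal $(K_M+B+\beta)$-steps, through strongly $\Q$-factorial varieties, which ends with a semi-ample transform or an extremal Fano contraction.
\end{thm}

\begin{thm}[{\cite[Corollary 1.2, Lemmas 3.1 and 2.2]{HL}}]\label{HL}
\ 
\begin{enumerate}[(1)]
\item If $(X,B)$ is a compact K\"ahler lc pair and $K_X+B$ is nef, then $K_X+B$ is a semi-ample $\R$-line bundle.
\item On a compact K\"ahler manifold $M$, the boundaries $B$ supported on a given snc divisor with $K_M+B$ pseudo-effective form a rational polytope. At its rational points, $\kappa(K_M+B)\geq0$.
\item Let $g\colon X\to T$ be a contraction of compact normal varieties. A vertical $\R$-Cartier divisor that is nef on the fibers of $g$ becomes the pullback of a divisor on $T$ after blowing up $X$ and $T$.
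\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{F2}}]\label{van}
Let $(T,\Theta)$ be an analytic snc pair with $\Theta$ a boundary, $f\colon T\to V$ a projective morphism, and $\mathcal F\sim_\R K_T+\Theta+f^*A$ a line bundle. Then every associated subvariety of $R^qf_*\mathcal F$ is the image of a stratum. If $A$ is ample for a projective morphism $g\colon V\to Z$, then $R^pg_*R^qf_*\mathcal F=0$ for $p>0$.
\end{thm}

\begin{thm}[{\cite[Theorem 2]{Fk}}]\label{fujiki}
Let $D$ be an effective Cartier divisor on a complex space $X$, and let $g\colon D\to Z$ be a contraction. If $\O_D(-D)$ is $g$-ample and $R^1g_*\O_D(-jD)=0$ for all $j>0$, then there is a blow-down of $X$ which extends $g$ and is an isomorphism outside $D$.
\end{thm}

If all thickenings $kD$ have contractions with the same fibers, then the vanishing holds for $kD$ with $k\gg0$ near any compact set, by Serre's theorem.

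\section{Convergence of formal contractions}\label{sec3}

In this section, an analytic algebra is a finite product of local analytic algebras. A subalgebra of an analytic algebra, or of its completion, is {\em large} if it contains generators of an ideal of definition. The reduction in (b) below follows the pattern of \cite{Ko}.

\begin{lem}\label{algebra}
Let $S$ be an analytic algebra. Let $S_0\subset S$ be
\begin{enumerate}[(a)]
\item the kernel of a derivation $\delta\colon S\to Q$ into a finite module, or
\item the equalizer of two finite homomorphisms $p,q\colon S\to T$.
\end{enumerate}
If the corresponding subalgebra of $\widehat S$ is large, then $S_0$ is large.
\end{lem}

\begin{proof}
If $S_0$ is large, then $S$ is finite over a convergent power series ring over which $\delta$ or $p-q$ is linear. Then $S_0$ is an analytic algebra, and its completion is the formal kernel. So we may impose the conditions in successive stages. We use induction on $d=\dim S$, the case $d=0$ being trivial. Let $f=(f_1,\dots,f_N)$ be formal solutions that generate an ideal of definition.

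(a) Let $\mathfrak n$ be the nilradical. Filtering $Q$, we may assume $\mathfrak nQ=0$. Then $\delta|_{\mathfrak n}$ is $S$-linear, and we may pass to $S/\mathfrak n\to Q/\delta\mathfrak n$. So assume that $S$ is reduced and that $\delta S$ generates $Q$. The module $\widehat Q$ is a quotient of $\Omega_{\widehat S/\C[[f]]}$, which vanishes at the generic points. Hence $J={\rm Ann}\,Q$ satisfies $\dim S/J<d$. As $\delta(J^2)=0$, we conclude by applying the induction hypothesis to $S/J^2$.

(b) The equalizer modulo a power of the nilradical of $T$ is the kernel of a derivation on the equalizer modulo the preceding power. By (a), we may assume that $T$, and then $S$, is reduced. Let $S'$ and $T'$ be the normalizations of the $d$-dimensional parts, and let $T''$ be the algebra of the other components of $T$. The maps $p,q$ extend to $S'\to T'$. Let $S^*$ be their equalizer.

The formal completions of the correspondence $(p,q)$, of its inverse, and of all their composites lie in ${\rm Spec}\,\widehat S'\otimes_{\C[[f]]}\widehat S'$. This scheme has finitely many $d$-dimensional components. Thus $(p,q)$ generates a finite analytic equivalence relation of pure dimension $d$. For $u\in S'$, the elementary symmetric functions of the values of $u$ on a general equivalence class belong to $S^*$, by normality. So $S^*$ is large.

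Choose an ideal $\mathfrak c$ in the radical of $S^*$, with $\dim S^*/\mathfrak c<d$, so small that $\mathfrak b=\mathfrak cS'$, extended by zero to the other components, is an ideal of $S$ killed by both maps to $T''$. Consider the pairs $(a,a^*)\in S/\mathfrak b\times S^*/\mathfrak c$ such that
$$a=a^*\ \text{in}\ S'/\mathfrak b,\qquad p(a)=q(a)\ \text{in}\ T''.$$
This is a problem of type (b) in dimension less than $d$, and $f$ solves it formally. Hence these pairs form a large subalgebra. Given such a pair, lift it to $S\times S^*$, and correct $a$ by an element of $\mathfrak b$ so that $a=a^*$ in $S'$. Then $a\in S_0$. Also $\mathfrak c\subset S_0$ and $\mathfrak b^2\subset\mathfrak cS$. Therefore $S_0$ is large.
\end{proof}

\begin{prop}\label{conv}
Let $E$ be a compact analytic subset of a complex space $X$, and let $L$ be a line bundle on $X$ that is ample on $E$. Suppose that formal functions $f_1,\dots,f_N$ along $E$ generate an ideal of definition. Then $E$ is the common zero set of finitely many holomorphic functions on a neighborhood of $E$.
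\end{prop}

\begin{proof}
We work with germs along $E$, and call $X$ {\em convergent} if the conclusion holds. In that case the functions define a proper map. By Grauert's theorems, $\O(X)$ is then an analytic algebra, coherent cohomology is finite over it, and the completion of this cohomology is the formal cohomology. The hypotheses pass to spaces projective over $X$. We use induction on $n=\dim X$.

\step{Step 1} We reduce to the smooth case. Suppose that $X_1\subset X$ is convergent and is defined by an ideal $\mathcal M$ of square zero. The obstruction to lifting functions is a derivation $\O(X_1)\to H^1(X_1,\mathcal M)$, so $X$ is convergent by Lemma \ref{algebra}(a). Now let $X$ be reduced, with normalization $X'$ and conductor subspaces $A\subset X$ and $A'\subset X'$. Then $\O(X)=\O(X')\times_{\O(A')}\O(A)$. By induction and Lemma \ref{algebra}(b), it suffices to treat $X'$, and hence a resolution of $X'$. So assume that $X$ is smooth, $E$ is connected, and $E\neq X$.

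By Grothendieck's existence theorem, the completion of $X$ comes from a regular integral scheme $\mathcal X$ of dimension $n$, projective over the complete local ring $R=H^0(\mathcal X,\O)$. Put $r=\dim R$. An analytic subspace $A\subset X$ defines a closed subscheme $\widehat A\subset\mathcal X$.

\step{Step 2} Take a Zariski open subset of the reduced Douady space of $X$ whose members $C$ have $h^0(\O_C)=1$ and a fixed Hilbert polynomial. Let $\mathcal D$ be the normalization of its closure, with universal family $p\colon\mathcal U\to\mathcal D$ and evaluation $e\colon\mathcal U\to X$. Let $\mathcal D_E$ be the set of members supported on $E$.

By flatness and normality, $p_*\O_{\mathcal U}=\O_{\mathcal D}$. So the $f_j$ descend to the maximal ideal of $\widehat\O_{\mathcal D,c}$ for each $c\in\mathcal D_E$. Hence $\mathcal D_E$ is the preimage of the Hilbert scheme of the projective scheme $\{f=0\}$. In particular $\mathcal D_E$ is compact, and $\det p_*e^*L^k$ is ample on it for $k\gg0$. Moreover $e^{-1}(E)=p^{-1}(\mathcal D_E)$ near the latter set, and the $f_j$ descend to formal functions along $\mathcal D_E$. Thus $(\mathcal D,\mathcal D_E)$ satisfies our hypotheses, and $e$ is a proper map of germs.

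Consider an arc ${\rm Spec}\,\C[[t]]\to\mathcal X$ such that the reduced fiber of $\mathcal X/R$ through its generic point satisfies the open conditions defining $\mathcal D$. The flat closure of this fiber gives a formal arc in $\mathcal D$, after a finite base change. So the original arc lies in $\widehat{e(\mathcal U)}$. Note that generic points of arcs are dense in every locally closed subset of $\mathcal X$.

\step{Step 3} Suppose $r<n$. The general fiber of $\mathcal X/R$ is smooth and connected, with trivial normal bundle of rank $r$. Apply Step 2 to the smooth connected $C$ with the same Hilbert polynomial and with $h^0(N_{C/X})\leq r$. Then $e$ is surjective and $\dim\mathcal D\leq r$. By induction $\mathcal D$ is convergent, and hence so is $\mathcal U$. Take a component of $\mathcal U$ that maps onto $X$. Its functions descend to a finite cover of $X$, and the coefficients of their characteristic polynomials cut out $E$.

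\step{Step 4} Suppose $r=n$. Then $\mathcal X\to{\rm Spec}\,R$ is birational, so $H^0(\mathcal X,L^{-1})$ generates $L^{-1}$ outside the exceptional locus. The reduced fibers of positive dimension have finitely many Hilbert polynomials. Let $A$ be the union of $E$ and the corresponding sets $e(\mathcal U)$. Then $\widehat A$ contains the exceptional locus. We have $p_*(e^*L^{-1}|_{\mathcal U_{\rm red}})=0$, so formal sections of $L^{-1}$ vanish on $\mathcal U_{\rm red}$. Hence $A\neq X$.

Choose $l$ such that the base ideal of $H^0(\mathcal X,L^{-1})$ contains $\widehat I_A^{\,l}$. The subspace $A'$ defined by $I_A^{l+1}$ is convergent by induction, so $H^0(A',L^{-1})$ is dense in the formal sections on $A'$. Let $\mathfrak a\supset I_A^{l+1}$ be the ideal on $X$ given by the base ideal of $H^0(A',L^{-1})$. Then $\mathfrak a\supset I_A^l$, hence $I_A^{l+1}\subset I_E\mathfrak a$. Therefore $(\mathfrak a\otimes L^{-1})|_E$ is globally generated.

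Blow up $\mathfrak a$. Let $G$ be the resulting divisor and $E'$ the preimage of $E$. On $E'$, the divisor $-G-L$ is nef and $-G+mL$ is ample for $m\gg0$. So $-G$ is ample on $E'$, and $E'\subset G$ unless $E'$ is a point. Every $kG$ is convergent by induction. By Theorem \ref{fujiki}, $E'$ is a fiber of a blow-down. Hence $X$ is convergent.
\end{proof}

\section{Contraction theorem in K\"ahler setting}\label{sec4}

Until Theorem \ref{bpf}, $W$ is a point $y$. Let $\alpha$ be a nef class, and let $C$ be a compact variety over $y$. We write $\nu(\alpha,C)$ for the largest $k$ such that $\alpha^k\neq0$ in the cohomology of a compact K\"ahler manifold mapping onto $C$. This does not depend on the manifold.

\begin{defn}
Let $N$ be a possibly non-reduced space. We say that $\alpha$ {\em contracts} $N$ if there is a contraction $g\colon N\to Z$ over $Y$ with $\dim g(C)=\nu(\alpha,C)$ for all subvarieties $C\subset N_y$.
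\end{defn}

By the rigidity lemma, $g$ is unique. By Stein factorization, $\alpha$ then contracts every space mapping to $N$.

If $\alpha-L$ is K\"ahler for an $\R$-line bundle $L$, then $-L$ is $g$-ample. Indeed, we may assume that $L$ is rational. Every subvariety of a fiber is then Moishezon, and the Nakai--Moishezon criterion applies.

\begin{lem}\label{glue}
\ 
\begin{enumerate}[(1)]
\item Let $S\to T$ be a surjection of normal varieties and $\alpha$ a class on $T$. If $\alpha$ contracts $S$, then it contracts $T$.
\item Let $N'\subset N$ be a subspace, $C\subset N$ a subvariety, and $\tau\colon C^\nu\to C$ its normalization. Suppose that the ideal of $N'$ is $\tau_*\mathcal K$ for a nonzero torsion-free sheaf $\mathcal K$. Suppose that $\alpha$ contracts $N'$, that it contracts $C^\nu$ by a morphism $g$, and that $R^1g_*\mathcal K=0$. Then $\alpha$ contracts $N$. If $C\subset N'$ as sets, then every function on $N'$ near a fiber of its contraction lifts to $N$.
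\end{enumerate}
\end{lem}

\begin{proof}
(1) By rigidity we may assume that $S\to T$ is finite, and then that it is Galois. The contraction of $S$ is equivariant by uniqueness, and we take the quotient.

(2) Let $g'\colon N'\to Z'$ be the contraction. Suppose $C\subset N'$. For a fiber $E$ of $g'$, the set $\tau^{-1}(E)$ is a finite union of fibers of $g$. Hence $H^1(E,\tau_*\mathcal K)=0$, and functions lift. Lifting local embeddings of $Z'$ shows that $(Z',g'_*\O_N)$ is a complex space.

Suppose $C\not\subset N'$. Then $\mathcal K$ is the ideal of a subspace $A\subset C^\nu$, and $N$ is the pushout of $N'\leftarrow A\to C^\nu$. The vanishing says that $A\to g(A)$ is a contraction, so $g'$ induces a finite morphism $g(A)\to Z'$. The pushout of this morphism and the closed embedding $g(A)\subset g(C^\nu)$ is the required space.
\end{proof}

\begin{defn}
Let $\alpha$ be a class on a normal variety $V$. A {\em datum} for $\alpha$ is a projective contraction $f\colon M\to V$ from a smooth variety, with an snc $\R$-divisor $B$, such that
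\begin{itemize}
\item $\I=f_*\O_M(-\fl B)$ is a nonzero ideal of $\O_V$, and
\item $\alpha-(K_M+B)-\omega$ contains a smooth semipositive form, for some K\"ahler class $\omega$ on $V$.
\end{itemize}
The datum is {\em strict} if $f$ is bimeromorphic, $f_*B\geq0$, and $\alpha-(K_M+B)$ is K\"ahler.
\end{defn}

We may blow up $M$ without changing $\I$. We take the crepant boundary and, in the strict case, add a small anti-ample exceptional divisor. The next lemma is a weak canonical bundle formula (cf.~\cite{HP}).

\begin{lem}\label{cbf}
If $\alpha$ has a datum with ideal $\I$, then it has a strict datum whose ideal contains $\I$.
\end{lem}

\begin{proof}
We may assume that $f$ lifts to $f'\colon M\to V'$, where $V'\to V$ is a projective resolution with an anti-ample exceptional divisor $E$. The sheaf $\mathcal E=f'_*\O_M(-\fl B)$ has rank one. Its double dual is $\O_{V'}(-D)$, where $D$ has effective pushforward to $V$.

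Fix forms representing $\alpha$ and $\omega$. The line bundle $-\fl B-K_M$ has a singular metric with trivial multiplier ideal and curvature at least $\omega-\alpha$. Twist it by local potentials of $\omega-\alpha$, and apply the positivity of the $L^2$ metric on direct images \cite[Theorem 21.1]{HPS}. We obtain a current $\Theta\geq\omega$ in the class $\alpha-K_{V'}-D$. By Fubini's theorem, $\mathcal E(D)\subset\mathcal J(\Theta)$.

Replace the summand $\omega$ of $\Theta$ by $\epsilon[E]$ plus a K\"ahler form. For small $\epsilon$, this does not change $\mathcal J(\Theta)$, by strong openness \cite{GZ}. Demailly's regularization \cite{De}, on a neighborhood of the fiber, gives a less singular K\"ahler current with analytic singularities. A log resolution of this current and of $D$ gives the strict datum.
\end{proof}

For compact $V$, the next statement is a variant of \cite[Theorem 1.6]{HX}. Step 1 of the proof follows their method.

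\begin{prop}\label{qlog}
Let $\alpha$ be a nef class on $V$ which has a datum with ideal $\I$. If $\alpha$ contracts the subspace defined by $\I$, then it contracts $V$.
\end{prop}

\begin{proof}
We use induction on $\dim V$. By Lemma \ref{cbf}, we may assume that the datum is strict. Put $\omega_M=\alpha-(K_M+B)$.

\step{Step 1} Let $G\geq0$ be a divisor on $M$ with $\alpha-G$ nef. After blowing up and slightly increasing $B$, we may assume that $B_c=B+cG$ is snc, and that $\fl{B_c}$ gains one component at a time as $c\geq0$ grows. Let $N_c$ be defined by $\I_c=f_*\O_M(-\fl{B_c})$. We claim that $\alpha$ contracts every $N_c$.

Suppose that the ideal jumps at $c$ because of a component $S$. Let $\I'$ and $N'$ be the preceding ideal and subspace. Put $C=f(S)$ and $\mathcal F=\O_S(S-\fl{B_c})$. The class $(1+c)\alpha-(K_M+B_c)$ is K\"ahler, so Kawamata--Viehweg vanishing gives $\I'/\I_c=f_*\mathcal F$.

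If $C\subset N'$, then $\alpha$ contracts $C^\nu$. Otherwise $S$ has coefficient one in $B_c$, and $f_*\mathcal F$ is a nonzero ideal of $\O_C$. Then $S\to C^\nu$ and $(B_c-S)|_S$ form a datum for $(1+c)\alpha$, whose subspace maps to $N'$. So $\alpha$ contracts $C^\nu$ by induction. In both cases $\mathcal F-(K_S+\{B_c\}|_S)$ is ample over the target of this contraction. Vanishing and Lemma \ref{glue}(2) prove the claim.

\step{Step 2} Suppose that $V$ does not map to the point $y$. We may assume $\mathfrak m_y\O_M=\O_M(-G)$, and we apply Step 1. For every $k$, we have $\I_c\subset\mathfrak m_y^k\O_V$ when $c\gg0$. Hence $\alpha$ contracts $V_y$.

Let $E$ be a fiber of this contraction. For large $c$, the functions cutting out $E$ in $N_c$ lift to all further thickenings, by Lemma \ref{glue}(2). Together with $\mathfrak m_y$, they generate an ideal of definition along $E$. Also $-(K_M+B)$ is ample on $f^{-1}(E)$. By Proposition \ref{conv} on $M$, the set $E$ is a fiber of a contraction from a neighborhood $U_E\subset V$ to a Stein space. After shrinking $U_E$, its fibers over $y$ are fibers of the contraction of $V_y$.

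Cover $V_y$ by finitely many saturated open sets $U'_j\Subset U_{E_j}$. The fiber of $U_{E_j}$ through a point of $\overline{U'_j}\cap\overline{U'_k}$ lies in $U_{E_k}$. This holds over $y$, and hence over a neighborhood of $y$ by properness. So the local contractions agree on overlaps, and they glue.

\step{Step 3} Now let $V$ be compact. Put
$$\xi_m=K_M+\{B^+\}+\omega_M+m\alpha=(m+1)\alpha+B^--\fl{B^+}.$$
Suppose first that no $\xi_m$ is pseudo-effective. Theorem \ref{HX} gives extremal Fano contractions $X_m\to Z_m$. Their general fibers are $\epsilon$-lc Fano varieties, with $\epsilon$ independent of $m$, so they are bounded \cite{B3}. Thus they contain general complete intersection curves $C_m$ with $-K_{X_m}\cdot C_m$ bounded. These curves lie in the locus where $X_m$ is isomorphic to $M$, and
$$(\omega_M+m\alpha)\cdot C_m\leq-K_{X_m}\cdot C_m.$$
So they have finitely many homology classes in $M$, and $\alpha\cdot C_m=0$ for $m\gg0$.

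Fix such an $m$. As $\xi_m\cdot C_m<0$, a component $S$ of $\fl{B^+}$ dominates $Z_m$. The transform of $\alpha$ on $X_m$ comes from $Z_m$. It exceeds $\alpha$ by an effective divisor, which is anti-nef on the fibers and hence vertical. By Theorem \ref{HL}(3), $\alpha$ comes from a modification $T$ of $Z_m$. By hypothesis $\alpha$ contracts $S$. By Lemma \ref{glue}(1), it contracts $T$, and hence $V$.

\step{Step 4} Suppose that $\xi_m$ is pseudo-effective. By Theorem \ref{HX}, both $\xi_m$ and $\xi_{m+1}$ have semi-ample positive parts, say $P$ and $g^*\omega_T$, where $g$ is a contraction onto $T$. By (N1), $g^*\omega_T-P-\alpha$ is effective, so $\alpha$ vanishes on the general fiber of $g$. By (N2), $(m+2)\alpha-g^*\omega_T$ is represented by an effective divisor, which must be vertical. By Theorem \ref{HL}(3), after blowing up and changing $\omega_T$, we have a contraction $g\colon M\to T$ of manifolds with
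$$\alpha=g^*(\omega_T+\delta D).$$
Here $\omega_T$ is K\"ahler, $\delta>0$, and $D$ is an effective Cartier divisor.

By Step 1, $\alpha$ contracts $lg^*D$ for all $l$. The torsion of $R^1g_*\O_M$ along $D$ is bounded, so $g_*\O_{lg^*D}\to g_*\O_{kg^*D}$ has image $\O_{kD}$ for $l\gg k$. Hence $\omega_T+\delta D$ contracts every $kD$, and $-D$ is relatively ample. This class is nef, and it is big on every subvariety not contained in $D$. By Theorem \ref{fujiki} it contracts $T$. So $\alpha$ contracts $M$, and hence $V$.
\end{proof}

\begin{thm}\label{bpf}
Let $W$ be arbitrary, and let $\alpha$ be a nef class on a normal variety $V$ which has a K\"ahler class. Assume one of the following.
\begin{enumerate}[(a)]
\item On a projective modification $M$ of $V$, the class $\alpha-(K_M+B)$ is K\"ahler, where $B$ is snc, has coefficients less than one, and has effective pushforward to $V$.
\item There are an lc pair $(X,\Delta)$, a projective contraction $X\to V$, and an $\R$-line bundle $L$ on $V$ such that $K_X+\Delta\sim_\R L$ and $\alpha-L$ is K\"ahler.
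\end{enumerate}
Then $\alpha$ is the pullback of a K\"ahler class by a contraction $g\colon V\to Z$, and $R^ig_*\O_V=0$ for $i>0$. In case (a), locally over $Z$, every class on $V$ has a positive multiple of the form $K_V+\Theta$, with $(V,\Theta)$ klt and $\Theta$ big.
\end{thm}

\begin{proof}
The contractions obtained over neighborhoods of points of $W$ glue by uniqueness, and the class descends by Lemma \ref{descent}. So assume $W=\{y\}$. In case (a), $\alpha$ contracts $V$ by Proposition \ref{qlog}.

In case (b), we use the filtration from Ambro's and Fujino's adjunction for quasi-log structures. Let $M\to X$ be a log resolution with crepant boundary $B$, and let $f\colon M\to V$ be the induced map. Put $T=B^{=1}$ and $A=T-\fl B$. The divisor $A$ is effective and exceptional over $X$. Let $C_1,\dots,C_k$ be the images of the strata of $T$ other than $V$, ordered by increasing dimension, and put $C_{k+1}=V$. We may assume that the $f^{-1}(C_j)$, for $j\le k$, are divisors forming an snc divisor with $B$. Then a stratum with image $C_j$ lies in a component of $T$ with image $C_j$. We show inductively that $\alpha$ contracts the reduced space $N_j=C_1\cup\dots\cup C_j$.

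Let $S$ be minimal among $M$ and the strata of $T$ with image $C_j$. Write $K_S+B_S=(K_M+B)|_S$. Locally over $X$, a $(K_M+B^+)$-MMP contracts $B^-$ and yields a dlt blow-up \cite{F1}. This MMP is an isomorphism at the general point of $S$, and the different on the transform of $S$ is effective. Therefore sections of $\O_S(-\fl{B_S})$ over open subsets of $X$ are holomorphic functions. Thus $(S,B_S)$ is a datum over the Stein factorization of $S\to C_j$. Its subspace is reduced and maps to $N_{j-1}$. By Proposition \ref{qlog} and Lemma \ref{glue}(1), $\alpha$ contracts $C_j^\nu$. For $j=k+1$ we are done.

For $j\leq k$, let $T_j$ be the sum of the components of $T$ that map into $N_j$. The ideal of $N_j$ is $f_*\O_M(A-T_j)$, and
$$A-T_j\sim_\R K_M+\{B\}+(T-T_j)-L.$$
No stratum of $T-T_j$ maps into $C_j$. By Theorem \ref{van}, the ideal of $N_{j-1}$ in $N_j$ is therefore $f_*\O_{T'}(A-T_{j-1})$, where $T'=T_j-T_{j-1}$. All strata of $T'$ map onto $C_j$, so $T'$ maps to $C_j^\nu$. Theorem \ref{van} gives the vanishing needed in Lemma \ref{glue}(2). Hence $\alpha$ contracts $N_j$.

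In both cases we now have $g\colon V\to Z$. The vanishing of $R^ig_*\O_V$ follows from Kawamata--Viehweg vanishing or Theorem \ref{van}. So $\alpha$ descends to $Z$. On a K\"ahler resolution of any subvariety of $Z_y$, it is nef with positive top power, and hence big \cite{DP}.

We show by induction on the dimension that $\alpha$ is K\"ahler on every analytic subset $F\subset Z_y$, as in \cite[Proposition 3.3]{DP}. K\"ahler currents on resolutions of the components give a smooth K\"ahler potential $\psi$ on $F\setminus F'$ that tends to $-\infty$ along a nowhere dense analytic set $F'$. By induction there is a K\"ahler potential $\varphi$ near $F'$. For $c\gg0$, a regularized maximum of $\psi$ and $\varphi-c$ is a K\"ahler potential on $F$.

Finally, in case (a), let $\xi$ be a class on $V$. Locally over $Z$, the class $\epsilon\xi-(K_M+B)$ is an ample $\R$-line bundle for small $\epsilon$. Add a general member of it to $B$, and push forward to $V$.
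\end{proof}

\section{Minimal model program in K\"ahler setting}\label{sec5}

\begin{defn}[Triples]
A {\em triple} $(M,B,\beta)$ consists of a smooth variety which has a K\"ahler class, an snc boundary, and a semi-ample class. Its {\em adjoint class} is $\gamma=K_M+B+\beta$. The triple is
\begin{itemize}
\item of {\em type I} if $\beta+L$ is K\"ahler for some $\R$-line bundle $L$, that is, if $\beta$ is the pullback of a K\"ahler class by a projective morphism,
\item of {\em type II} if $\beta=0$ and $W$ is Stein compact,
\item {\em admissible} if it is of type I or II, and
\item {\em special} if $\fl B=0$ and $\beta$ is K\"ahler.
\end{itemize}
\end{defn}

On a log resolution of $(M,B)$ there is a triple of the same kind whose adjoint class is $\gamma$ plus an effective exceptional divisor. We take the effective part of the crepant boundary. In the special case we also move a small anti-ample exceptional divisor from $\beta$ to the boundary. By (N2), we may make this replacement when we study positive parts.

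\begin{defn}[Models]\label{def-model}
Let $M\dashrightarrow X$ be a bimeromorphic contraction to a normal variety with a K\"ahler class, such that every class on $M$ has a transform on $X$. For a prime divisor $v$ over $M$, put $a(v,X)=a(v,M,B)+v(E_\gamma)$, where $a(v,M,B)$ is the log discrepancy.

We call $X$ a {\em model} of the triple if $X$ and $M$ share a Zariski open set $U$ such that $a(v,X)>0$ whenever the center of $v$ misses $U$. It is a {\em minimal model} if moreover $\gamma_X$ is nef and $E_\gamma$ has positive coefficients along the contracted divisors of $M$. In that case $\gamma_X$ is the positive part of $\gamma$.
\end{defn}

Let $\widetilde M$ be a common log resolution which is an isomorphism over $U$ and on which the complement of $U$ is a divisor. We call it a {\em good resolution}. Write $\gamma_X=K_{\widetilde M}+\widetilde B+\beta$. Then $X$ is a model exactly when the coefficients of $\widetilde B$ outside $U$ are less than one. This condition is open under perturbation of the triple, and it is preserved by extremal $\gamma$-steps.

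The transform of a K\"ahler class on $\widetilde M$ provides an exceptional divisor that is ample over $X$. So for a K\"ahler class $\omega$ on $X$ and $t>0$, a small perturbation of $\widetilde B$ gives
\begin{equation}\label{perturb}
\gamma_X+t\omega=K_{\widetilde M}+B'+\omega',
\end{equation}
with $\omega'$ K\"ahler and $B'$ as in Theorem \ref{bpf}(a). For special triples we may also take $t=0$. In particular $X$ is locally of klt type. Up to an effective exceptional divisor, \eqref{perturb} is the adjoint class of a special triple. Note also that $X$ is a model of $(\widetilde M,\widetilde B^+,\beta+t\omega)$ for all $t\geq0$.

\begin{defn}[Scaled sequences, cf.~{\cite[Definition 3.1]{EH}}]\label{def-scaled}
Consider a variety $V$ with a class $\gamma$ in one of two settings.
\begin{enumerate}[(A)]
\item $V$ is a model of a triple, and $\gamma$ is the transform of the adjoint class.
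\item There is a projective contraction from an lc pair $(X,\Delta)$ to $V$, and $\gamma$ is an $\R$-line bundle with $K_X+\Delta\sim_\R\gamma$.
\end{enumerate}
Let $\omega$ be a K\"ahler class on $V=V_0$, and let $\lambda_0\geq0$ be minimal with $\gamma+\lambda_0\omega$ nef. If $\lambda_0=0$, we stop. Otherwise Theorem \ref{bpf} gives the contraction $V_0\to Z_0$ of this class. If it is a Fano contraction, we stop. If it is bimeromorphic, let $V_1$ be the ample model of $\gamma$ over $Z_0$.

In (A), $V_1$ exists locally over $Z_0$ by Theorem \ref{bpf} and \cite{F1}, and the local models glue. In (B), it is the ample model of a good minimal model $(X_1,\Delta_1)$ over $Z_0$ (Theorem \ref{proj}). If $X=V$ in (B), we take $X_1=V_1$, and we obtain a $(K_X+\Delta)$-step.

Define $\omega_1$ on $V_1$ by requiring that $\gamma_1+\lambda_0\omega_1$ and $\gamma+\lambda_0\omega$ come from the same class on $Z_0$. For $t$ slightly less than $\lambda_0$, the class $\gamma_1+t\omega_1$ is K\"ahler. For $0<s<t$, the class $\gamma_1+s\omega_1$ is a positive multiple of $\gamma_1$ plus a K\"ahler class. So we can continue, and we obtain thresholds $\lambda_0>\lambda_1>\cdots$. We call this the {\em scaled sequence}. In (A), we always take $\omega$ as in the next lemma, so that all $V_i$ are models.
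\end{defn}

\begin{lem}[cf.~{\cite[Proposition 6.2]{HH}, \cite[Lemma 2.7]{EH}}]\label{generic}
Assume (A), or (B) with $X=V$. If $\omega$ is very general, then every class on $V$ has a transform on each $V_i$, and this transform lies in $\R\gamma_i+H^{1,1}(Z_i)$. In (A), all contractions are extremal.
\end{lem}

\begin{proof}
Fix a modification $M$ of $V$. Let $H$ be the image of $H^{1,1}(V)$ in $H^2(M_W,\R)$, and let $\Lambda$ be the countable set of restrictions to $H$ of rational linear forms. Choose $\omega$ so that $l(\gamma)l'(\omega)\neq l'(\gamma)l(\omega)$ for all linearly independent $l,l'\in\Lambda$ with $l(\gamma)\neq0$.

Suppose that the transforms $\xi_i$ exist. The coefficients of $E_\xi$ are determined by rational linear equations. So a curve $C\subset V_i$ defines an element $\xi\mapsto\xi_i\cdot C$ of $\Lambda$. The curves over $Z_i$ kill $\gamma+\lambda_i\omega$ but not $\gamma$, so their forms are proportional. By Lemma \ref{descent}, $\xi_i\in\R\gamma_i+H^{1,1}(Z_i)$. Hence $\xi_{i+1}$ exists. In (A), every class on $V_i$ is a transform from $V$.
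\end{proof}

The following theorem is the technical core of the paper.

\begin{thm}\label{linear}
Let $(M,B_0,\beta_0)$ and $(M,B_1,\beta_1)$ be admissible triples, with $B_0+B_1$ snc and with pseudo-effective adjoint classes $\gamma_0$ and $\gamma_1$. Then $\gamma_t=(1-t)\gamma_0+t\gamma_1$ has a positive part for $0\leq t\ll1$, and this positive part is an affine function of $t$.
\end{thm}

\begin{rem}\label{criterion}
In a scaled sequence, $\gamma_i+t\omega_i$ is the positive part of $\gamma+t\omega$ for $t\in[\lambda_i,\lambda_{i-1}]$. In (B) this is understood after pullback to $X$. Suppose that the sequence is infinite, with $\lambda_i\to\lambda$, and that the positive part is affine on $[\lambda,\lambda+\epsilon]$. Then $\gamma_i+\lambda\omega_i$ is the positive part at $\lambda$ for $i\gg0$. This is absurd, since it is negative on the curves over $Z_i$. If affineness is known only over a subset of $W$, we conclude that the steps are eventually isomorphisms over that subset. This is the argument of \cite[Lemma 3.4]{EH}.
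\end{rem}

\begin{lem}[cf.~{\cite[Proposition 3.2]{B2}}]\label{gap}
In the setting of Theorem \ref{linear}, let $X$ be a minimal model for $\gamma_0$. For $0<t\ll1$, all steps of a scaled sequence for $\gamma_t$ starting from $X$ are $\gamma_0$-trivial. If the sequence is finite, then its last term is a minimal model for all $\gamma_s$ with $0<s\leq t$, and the conclusion of Theorem \ref{linear} holds.
\end{lem}

\begin{proof}
Put $n=\dim M$. We first record a length estimate. Let $X'\to Z$ be a contraction in a scaled sequence of kind (A), and let $z\in Z_W$ have a nontrivial fiber. Choose a curve $C$ of minimal degree in an extremal ray of $\overline{\rm NE}(X'/Z;z)$. Then
\begin{equation}\label{length}
\eta\cdot C\geq-2n
\end{equation}
for the adjoint class $\eta$ of every generalized lc structure on $X'$ near the fiber. Indeed, on a resolution we have $K+B'+A\sim_\R0$ over $Z$, with $B'$ as in \eqref{perturb} and $A$ ample. Taking a convex combination, we can write $(1-\epsilon)\eta$ as the log canonical divisor of a klt pair. Now apply the bound on lengths of extremal rays \cite{F1}.

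By openness, we may assume that $X$ is a model for $\gamma_1$, and that $E_{\gamma_1}$ is positive along the contracted divisors. Regard $\beta_0$ as an element of $H^2(M_W,\R)$. Choose a small rational simplex around $(B_0,\beta_0)$ in the smallest rational affine subspace containing it. We get $\gamma_{0,X}=\sum r_j\eta_j$ in the cohomology of a good resolution. Here the $r_j>0$ are linearly independent over $\Q$, and $\eta_j=K_{\widetilde M}+\widetilde B_j+\beta^{(j)}$ is rational. The divisor $\widetilde B_j$ has coefficients at most one and effective pushforward, and $\beta^{(j)}$ is non-negative on curves. Fix $m$ such that all $m\eta_j$ are integral.

Suppose that the steps up to $X'$ are $\gamma_0$-trivial. They are $\gamma_1$-negative, so $X'$ is a model for $\gamma_1$. By independence, the $\eta_j$ vanish on curves of a common resolution that are contracted over $X'$. Near $z$, the class $m\eta_j$ is a line bundle on this resolution (Lemma \ref{descent}). It descends to a line bundle on $X'$, because $X'$ is of klt type: run an MMP over $X'$ and use the contraction theorem. So $\eta_j\cdot C\in\frac1m\Z$, and \eqref{length} applies to $\eta_j$ and to $\gamma_1$.

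Therefore $\gamma_0\cdot C$ is either zero or at least a constant $\delta>0$ depending only on $n$, $m$ and the $r_j$. If $(1-t)\delta>2nt$, then $\gamma_t\cdot C<0$ forces $\gamma_0\cdot C=0$. By extremality, the next step is $\gamma_0$-trivial. A Fano contraction cannot occur, as $\gamma_t$ is pseudo-effective. The last assertion follows by convexity.
\end{proof}

The next lemma is a form of Shokurov's special termination.

\begin{lem}\label{special}
Assume Theorem \ref{linear} in dimension less than $\dim M$. Let $(M,B_t,\beta_t)$, for $0\leq t\leq t_0$, be an affine family of admissible triples with constant $\fl{B_t}$ and a common model $X_0$. Let $X_0\dashrightarrow X_1\dashrightarrow\cdots$ be extremal $\gamma_0$-steps. Suppose that $\gamma_{t_i}$ is nef on $X_i$ and trivial for the $i$-th step, where $t_0\geq t_1\geq\cdots>0$ and $t_i\to0$. Then the modified loci are eventually disjoint from the transform of $\fl{B_0}$.
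\end{lem}

\begin{proof}
Let $U_i$ be obtained from $U$ by removing the modified loci of the steps before $X_i$. After discarding finitely many steps, the same strata of $\fl{B_0}$ meet every $U_i$. Let $S$ be such a stratum, and let $S_i$ be the normalization of its transform on $X_i$. By induction on $\dim S$, we may assume that the steps are isomorphisms near the transforms of all smaller such strata.

For a prime divisor $v$ over $S$, let $a_i(v)$ be its log discrepancy for the restriction of $K_{\widetilde M}+\widetilde B_0$ to the strict transform $\widetilde S$, where $\widetilde M$ is a good resolution of $X_i$. Then $a_{i+1}(v)\geq a_i(v)$. The inequality is strict exactly when the center of $v$ lies in the modified locus.

Write $\beta_0$ as a positive combination of integral classes that are non-negative on curves. Locally over $X_i$, these are nef line bundles, by Lemma \ref{descent}. Iterated generalized adjunction \cite[Remark 4.8 and Proposition 4.9]{BZ} is a computation on surface germs, so it applies here. It shows that the numbers $1-a_i(Q)$, for prime divisors $Q\subset S_i$, lie in a fixed DCC subset of $[0,1]$.

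Let $Q\subset S_{i+1}$ be a prime divisor in the modified locus of the $i$-th step. Then $a_0(Q)<1$, and its center on $S_0$ does not lie over a smaller stratum. There are only finitely many such valuations. By the DCC, each occurs for finitely many $i$. So we may assume that no such $Q$ occurs.

Now $S_0\dashrightarrow S_i$ is a bimeromorphic contraction, and $\gamma_{t,X_i}|_{S_i}$ is the positive part of $\gamma_{t,X_0}|_{S_0}$ for $t\in[t_i,t_{i-1}]$. By adjunction, for $t=0$ and $t=t_0$, the class $\gamma_{t,X_0}|_{S_0}$ is the adjoint class of an admissible triple on $\widetilde S$, up to an effective exceptional divisor. Apply Theorem \ref{linear}. For all large $i$ with $t_i<t_{i-1}$, the class $\gamma_{0,X_i}|_{S_i}$ is the positive part at $t=0$. Hence $a_i$ is eventually constant, and $S_i$ misses the modified locus.
\end{proof}

The lemma applies to an infinite scaled sequence on a model of an admissible triple. We use the family $(\widetilde M,\widetilde B^+,\beta+(\lambda+t)\omega)$, where $\lambda=\lim\lambda_i$.

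\begin{prop}\label{exist}
Assume Theorem \ref{linear} in dimension less than $\dim M$. Let $(M,B,\beta)$ be admissible, with $\gamma$ pseudo-effective. Let $D\geq0$ be a divisor with $B+D$ snc. Suppose that either
\begin{enumerate}[(a)]
\item $W=\{y\}$, and $D$ is the divisor on $M$ of a function on $Y$ vanishing at $y$, or
\item $\gamma=P+D$ with $P$ semi-ample, where $P=0$ unless the triple is of type I.
\end{enumerate}
Then the triple has a minimal model.
\end{prop}

\begin{proof}
Put $c=0$ and $P=0$ in (a), and put $c=1$ in (b). Then $c\gamma=P+D$. Write $D=D'+D''$, where $D'$ is the part supported in $\fl B$. We use induction on the number of components of $D''$. Let $\gamma_t=(1+ct)\gamma-tD'$ be the adjoint class of $(M,B+tD'',\beta+tP)$. Then
\begin{equation}\label{key}
(1+ct)\gamma_s=(1+cs)\gamma_t+(t-s)D'.
\end{equation}
By negativity, a model for $\gamma_t$ is a model for every $\gamma_s$ with $0\leq s\leq t$.

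\step{Step 1} Some $\gamma_\tau$ with $\tau>0$ has a minimal model. If $D''\neq0$, take $\tau$ maximal such that $B+\tau D''$ is a boundary. As $c\gamma_\tau=(1+c\tau)P+D+c\tau D''$, the induction hypothesis applies.

If $D''=0$, take $\tau\gg0$ and run a scaled sequence for $\gamma_\tau$. In (a), every curve lies in the transform of $D$. In (b), the steps are $P$-trivial by \eqref{length}, and hence $D$-negative. In both cases the sequence is finite by Lemma \ref{special}.

\step{Step 2} Let $X$ be a minimal model for $\gamma_t$, with $t>0$. Take $s$ slightly smaller than $t$, and run a scaled sequence for $\gamma_s$. By Lemma \ref{gap}, the steps are $\gamma_t$-trivial. By \eqref{key}, they are $D'$-negative, so the sequence is finite by Lemma \ref{special}. We get a common minimal model for the parameters in $[s,t)$. We call this operation a {\em move}.

\step{Step 3} Let $u\geq0$ be minimal such that $\gamma_t$ has a minimal model for all $t\in(u,\tau]$. Then $u<\tau$. By (N1) and \eqref{key}, the negative parts of these $\gamma_t$ involve only finitely many prime divisors of $M$, with coefficients convex in $t$. So the set of contracted divisors is constant on some interval $(u,t_1]$ with $t_1<\tau$.

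Start from a minimal model at $t_1$ and make a move. Let $t_2\geq u$ be minimal such that $\gamma_{t_2}$ is nef on the result. If $t_2>u$, then the result is a minimal model at $t_2$, since no coefficient of the negative part can drop to zero inside $(u,t_1]$. In that case we make another move, and so on.

Each move after the first contains a step, and all these steps are $D'$-negative. Lemma \ref{special}, with the origin at $\lim t_k$, shows that the process stops. We obtain a model $X$ for $\gamma_u$, with $\gamma_{u,X}$ nef and $E_{\gamma_u}\geq0$.

\step{Step 4} It remains to extract the contracted divisors of $M$ that have coefficient zero in $E_{\gamma_u}$. On a good resolution, raise the coefficients of $\widetilde B$ along all the other divisors exceptional over $X$, keeping them in $(0,1)$. The new adjoint class is $\gamma_{u,X}+F$, where $F\geq0$ is supported exactly on those divisors.

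Locally over $X$, this class is the log canonical divisor of a klt pair with big boundary, by Lemma \ref{descent} and the perturbation used in \eqref{perturb}. So a scaled sequence over the base $X$ is finite, by the finiteness of ample models \cite{F1}. It contracts exactly $F$ and is an isomorphism over $U$. The result is a minimal model for $\gamma_u$. By Step 2, $u=0$.
\end{proof}

\begin{prop}\label{boot}
Fix $W$ and a bimeromorphic class of varieties. Let $\mathcal A$ consist either of the triples of type I or of all admissible triples in this class. Suppose that every member with pseudo-effective adjoint class has a minimal model on each sufficiently high log resolution. Then Theorem \ref{linear} holds for $\mathcal A$, and scaled sequences on models of members of $\mathcal A$ are finite.
\end{prop}

\begin{proof}
By Lemma \ref{gap}, Theorem \ref{linear} follows if the scaled sequence for $\gamma_t$, starting from a minimal model $X$ for $\gamma_0$, is finite.

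Suppose that the first triple is special. By \eqref{perturb} and Theorem \ref{bpf}, the class $\gamma_{0,X}$ defines a contraction $X\to Z$, and the sequence runs over $Z$. Cover $Z_W$ by finitely many small Stein compact sets. Over each of them, the sequence consists of ample models for a segment of klt pairs with big boundaries. So it is finite \cite{F1}.

By this case, \eqref{perturb} and Remark \ref{criterion}, scaled sequences for special triples are finite. If the second triple is special, then so is the triple of $\gamma_t$ for $t>0$. Hence Theorem \ref{linear} holds in that case too. By \eqref{perturb} and Remark \ref{criterion} again, scaled sequences are finite for all members of $\mathcal A$. The general case follows.
\end{proof}

On a compact K\"ahler variety, we call a class {\em decomposable} if on some modification it is the sum of a semi-ample class and an effective divisor.

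\begin{lem}\label{decomp}
Let $S\to Z$ be a surjection of compact K\"ahler varieties. A class $\xi$ on $Z$ is decomposable if its pullback to $S$ is.
\end{lem}

\begin{proof}
Write $\xi=g^*\omega_T+D$ on a modification of $S$. Both terms vanish on the general fiber over $Z$. So $g$ factors meromorphically through the Stein factorization, and $D$ descends by Theorem \ref{HL}(3). Thus we may assume that $S\to Z$ is generically finite, and then that it is generically Galois, with group $\Gamma$ acting on $S$. Average the decomposition, replacing $g$ by the equivariant map $S\to\prod_\Gamma T$. The invariant K\"ahler class on the product descends to a K\"ahler class on its quotient \cite{Va}. The invariant divisor descends to $S/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
We use induction on $\dim M$. At the same time we prove the following statement.
\begin{itemize}
\item[$(*)$] If the base is a point, a pseudo-effective adjoint class of type I is decomposable.
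\end{itemize}
In Steps 1--3, we assume that the image of $M$ in $Y$ has positive dimension.

\step{Step 1} If $W$ is a point, the theorem holds for type I, by Propositions \ref{exist}(a) and \ref{boot}.

\step{Step 2} Let $W$ be arbitrary. Consider an infinite scaled sequence of kind (B), with $X$ bimeromorphic to $M$. We claim that $\lambda=\lim\lambda_i$ is zero.

Suppose $\lambda>0$. On a log resolution of $X$, the classes $\gamma+t\omega$ with $t\geq\lambda$ are adjoint classes of type I, up to an effective exceptional divisor. Let $y\in W$. By Step 1 and Remark \ref{criterion}, the steps are eventually isomorphisms over $y$. So $\gamma_i+\lambda\omega_i$ is nef over $y$ for some $i$. By Theorem \ref{bpf}, it is nef over a neighborhood of $y$, and all later steps are isomorphisms there. As $W$ is compact, we get a contradiction.

Now let $(M,B,\beta)$ be of type I with $\gamma$ pseudo-effective, where $\beta$ comes from a projective contraction $M\to V$. By Theorem \ref{proj}, $(M,B)$ has a good minimal model over $V$. Its log canonical divisor comes from an $\R$-line bundle $L$ on the ample model $V'$. For small $\delta>0$, the class $\delta L+\beta$ is K\"ahler on $V'$. Hence
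\begin{equation}\label{base}
L+\beta=(1-\delta)(L+\kappa),\qquad\kappa\ \text{K\"ahler on}\ V'.
\end{equation}
Follow the scaled sequence for $L$ and $\kappa$ until $\lambda_i\leq1$. We obtain a bimeromorphic contraction to an lc pair $(X',B')$ and an equality
\begin{equation}\label{good}
\gamma=\xi+N.
\end{equation}
Here $\xi$ is the pullback of a K\"ahler class by a contraction $X'\to Z'$. The divisor $N\geq0$ is exceptional over $X'$ and contains every contracted divisor of $M$. In particular, the positive part of $\gamma$ is semi-ample.

\step{Step 3} Let $W$ be arbitrary. Suppose that a scaled sequence on a model of a triple of type I is infinite, with limit $\lambda$. By Step 1, for each $y\in W$ some $\gamma_i+\lambda\omega_i$ is the positive part over $y$. By Step 2, it is non-negative on curves over a neighborhood of $y$. This contradicts the compactness of $W$ as before. So minimal models exist, and the theorem holds for type I by Proposition \ref{boot}.

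\step{Step 4} Let the base be a point, and let $(M,B,\beta)$ be of type I with $\gamma$ pseudo-effective. We prove $(*)$. Put $S=\fl B$.

Suppose that $\gamma-\epsilon S$ is pseudo-effective for some $\epsilon>0$. We may then assume that $(M,B)$ is klt. Construct $V'$ as in \eqref{base}. The class $L+\kappa$ has a datum with ideal $\O_{V'}$. By Lemma \ref{cbf}, Theorem \ref{HX} and (N2), it is decomposable. Hence so is $\gamma$.

Suppose that no $\gamma-\epsilon S$ is pseudo-effective. We use an argument of Gongyo \cite{Go}, as in \cite{LT}. Add a small K\"ahler class to $\gamma-\epsilon S$ and apply Theorem \ref{HX}. We get an extremal Fano contraction $X\to Z$, with general fiber $G$. The divisor $S_X$ is ample over $Z$, and $\gamma_X-\epsilon'S_X$ is trivial over $Z$ for some $\epsilon'\in[0,\epsilon)$.

A resolution of $G$ is rationally connected. So $\beta$ restricts on it to a combination of nef line bundles, with positive coefficients independent of $\epsilon$. The generalized pair on $G$ with boundary $B-\epsilon S$ and nef part $\beta$ is generalized klt. Let $\epsilon\to0$. By the ACC for generalized lc thresholds \cite[Theorem 1.5]{BZ}, the pair with boundary $B$ is eventually generalized lc. By the global ACC for numerically trivial generalized lc pairs \cite[Theorem 1.6]{BZ}, we can choose $\epsilon$ with $\epsilon'=0$.

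Replace $M$ by a log resolution that dominates $X$. On the general fiber of $M\to Z$, the class $\gamma$ is that of a divisor $E$ exceptional over $G$. As $\gamma$ is pseudo-effective, $E\geq0$. If $Z$ is a point, we are done.

Otherwise apply Step 2 with $Y=W=Z$ to get \eqref{good}. By (N2), on the general fiber we have $N=E$ and $\xi=0$. So $Z'\to Z$ is bimeromorphic, and a horizontal component of $S_X$ survives on $X'$. Let $S'$ be its normalization, and let $\widehat S$ be its strict transform on a common log resolution $\widehat M$.

Write $\xi=K_{\widehat M}+\widehat B+\beta$. The coefficients of $\widehat B$ are at most one, since $N\geq0$. By negativity, $\widehat B$ is at least the crepant pullback of $B'$. Hence $(\widehat B-\widehat S)|_{\widehat S}$ has effective pushforward to $S'$. So $\xi|_{\widehat S}$ is an adjoint class of type I, up to an effective divisor exceptional over $S'$. It is pseudo-effective, because $\xi$ is pseudo-effective on $Z'$ and $S'$ maps onto $Z'$. By induction and (N2), it is decomposable. By Lemma \ref{decomp}, so are $\xi$ and $\gamma$.

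This proves $(*)$. Propositions \ref{exist}(b) and \ref{boot} now give the theorem for type I when $M$ maps to a point.

\step{Step 5} Let $(M,B,0)$ be of type II with $\gamma$ pseudo-effective. We may assume that $Y$ is Stein, that $M$ is connected, and that a class $\omega$ is K\"ahler on all fibers. Let $W'$ be a compact semianalytic neighborhood of $W$, and consider the component of $M_{W'}$ that contains $M_W$. For $\epsilon>0$, a scaled sequence for $(M,B,\epsilon\omega)$ on this component is finite, by Steps 3 and 4. It cannot end with a Fano contraction. Letting $\epsilon\to0$, we see that $K_M+B$ is pseudo-effective on the very general fiber of this component over the interior of $W'$.

By Theorem \ref{HL}(2) and Baire's theorem, $B$ is a convex combination of rational boundaries $B_j$ such that a fixed multiple of $K_M+B_j$ has sections on a non-meager set of fibers. By Grauert's theorem and Cartan's theorem A, $K_M+B\sim_\R D\geq0$. Propositions \ref{exist}(b) and \ref{boot} finish the proof.
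\end{proof}

\section{Gluing of MMP and proofs of main results}\label{sec6}

\begin{thm}\label{finite}
Let $(X,\Delta)$ be an lc pair with a K\"ahler class $\omega$. Then the scaled sequence for $K_X+\Delta$ and $\omega$ is finite.
\end{thm}

\begin{proof}
The sequence over $W$ is obtained from the sequence over a larger set by restricting and omitting isomorphisms. So we may assume that $W$ is a finite union of semianalytic Stein compact sets $W_k$. Suppose that the sequence is infinite, with limit $\lambda$. Let $B$ be the crepant boundary on a log resolution $M$. Over $W_k$, the triples $(M,B^+,t\omega)$ with $t\geq\lambda$ are admissible, and their adjoint classes are pseudo-effective. By Theorem \ref{linear} and Remark \ref{criterion}, the steps are eventually isomorphisms over each $W_k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Exhaust $Y$ by compact semianalytic sets, and apply Theorem \ref{finite} to the components of their preimages. Scaled sequences are compatible with restriction, and a Fano contraction restricts to a Fano contraction. As $X$ is irreducible, the last threshold is the same for all these sequences. The last terms agree on overlaps, and so do their Fano contractions if that threshold is positive. Hence they glue over $Y$.
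\end{proof}

The first alternative of Theorem \ref{global} holds exactly when $K_X+\Delta$ is pseudo-effective on the very general fiber.

\begin{proof}[Proof of Theorem \ref{main}]
Shrink $Y$ so that $\omega$ is K\"ahler on all fibers, and keep the component of $X$ that contains $X_W$.

\step{Step 1} We show that every lc pair with a K\"ahler class, over any base, has a finite sequence of extremal steps ending with a log minimal model or a Mori fiber space. The argument is adapted from \cite[Lemma 2.7]{EH}.

For a modification $M\to X$, let $H(M)$ and $H(X)$ be the images of $H^{1,1}(M)$ and $H^{1,1}(X)$ in $H^2(M_W,\R)$. Put $\rho=\dim H(X)$, and let $c$ be $\dim H(M)$ minus the number of exceptional prime divisors. Both numbers are independent of $M$, and $\rho\leq c$ by negativity. An extremal step that contracts a divisor lowers $c$. Any other extremal step preserves $c$ and induces an injection $H(X)\to H(X^+)$.

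We use lexicographic induction on $(c,c-\rho)$. Run the scaled sequence for a very general K\"ahler class. By Lemmas \ref{generic} and \ref{descent}, the contraction of $X_i$ is extremal as long as $X_i$ has the same $c$ and $\rho$ as $X$. If these numbers change, the induction hypothesis applies. If they do not, Theorem \ref{finite} applies.

\step{Step 2} Let $V_0=X,V_1,\dots,V_r$ be the scaled sequence for the given $\omega$, with contractions $V_i\to Z_i$. Suppose that extremal steps with scaling of $\omega$ have led to a variety $X'$ with a morphism to $V_i$, such that the transforms of $K_X+\Delta$ and $\omega$ come from $V_i$. If $\lambda_i=0$, then $X'$ is a log minimal model.

Otherwise apply Step 1 to $X'$ over $Z_i$, with the compact set $(Z_i)_W$. The transform of $K_X+\Delta+\lambda_i\omega$ comes from a K\"ahler class on $Z_i$. So we obtain extremal steps over $Y$ with scaling of $\omega$. If $V_i\to Z_i$ is a Fano contraction, they end with a Mori fiber space. Otherwise they end with a log minimal model $X''$ over $Z_i$. By (N1), $X''$ is crepant to the ample model $V_{i+1}$, and hence maps to it. Induction on $i$ proves (1).

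\step{Step 3} By (N1), any two log minimal models are crepant. This gives the first assertion of (2).

Let $(X,\Delta)$ be klt with rational boundary. By Theorem \ref{global}, we may assume that $K_X+\Delta$ is nef on all fibers, and the question is local on $Y$. The relative log canonical algebra of a K\"ahler klt pair with rational boundary is locally finitely generated \cite[Theorem 1.3]{DHP}. So on a modification $M$ we have $l(K_X+\Delta)\sim P+N$ for some $l>0$, where $P$ is relatively free and $kN$ is the fixed part of $kl(K_X+\Delta)$ for all $k$.

Let $g\colon M\to Z$ be the contraction defined by $P$. By Theorem \ref{HL}(1) on the very general fiber over $Y$, the divisor $N$ is vertical. For $0\leq j\leq k$, the line bundles $kP+jN$ and $kP$ have the same direct image on $Y$. Hence $g_*\O_M(jN)=\O_Z$ for all $j\ge0$. So over each prime divisor of $Z$, the divisor $N$ omits some divisor that dominates it. As $N$ is nef over $Z$, the negativity lemma for such divisors \cite[Lemma 2.7]{HX} gives $N=0$. Therefore $K_X+\Delta$ is semi-ample locally over $Y$.
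\end{proof}

\end{document}
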